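\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Pp{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\Oc{\mathcal O}
\newcommand\Kc{\mathcal K}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Typical geodesic flows]{Ergodic components and mixing for typical geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every metric in any conformal class on a closed manifold, the set where the geodesic flow has a positive Lyapunov exponent consists of countably many ergodic components, each with the K-property. If the flow is partially hyperbolic, then it is almost surely accessible, exponentially mixing and Bernoulli.

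It follows that a \(C^\infty\)-generic partially hyperbolic geodesic flow is ergodic. No bunching, pinching or dynamical coherence is assumed.
\end{abstract}

\maketitle

\section{Introduction}
On a surface, the geodesics with a positive Lyapunov exponent form countably many ergodic components of the Liouville measure \cite{Pesin}. In higher dimensions a positive exponent can coexist with first integrals, as on the product of a hyperbolic surface with a circle. Two conjectures predict that this is exceptional. Froeschl\'e conjectured from numerical evidence that an orbit of a Hamiltonian system in general has either a full set of isolating integrals or none besides the energy \cite{Froeschle}. Pugh and Shub conjectured that accessibility and ergodicity hold on an open dense set of conservative partially hyperbolic systems \cite{PughShub}. We prove measure-theoretic forms of both predictions for chaotic geodesic flows. Only the metric is perturbed, and only within its conformal class.

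\subsection*{Statement of results}
Throughout, \((N,g)\) is a closed connected \(C^\infty\) Riemannian manifold of dimension \(n\ge2\), and \(k\ge5\) is an integer. A property holds for the \emph{typical} \(C^k\) metric conformal to \(g\) if there is a compactly supported probability measure \(\Pp\) on \(C^k(N)\) such that, for \emph{every} \(h_0\in C^k(N)\), it holds for \(e^{2(h_0+h)}g\) for \(\Pp\)-almost every \(h\). This is prevalence in the sense of \cite{HSY}, and it implies \(C^k\)-density. The \emph{chaotic set} of a metric is the set of unit vectors at which its geodesic flow has a positive Lyapunov exponent. Ergodic properties refer to the normalized Liouville measure \(m\).

\begin{theorem}[Countably many components]\label{THMComponents}
For the typical \(C^k\) metric conformal to \(g\), the chaotic set is, up to a null set, a union of at most countably many invariant sets of positive measure, on each of which the geodesic flow has the K-property.
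\end{theorem}

Under partial hyperbolicity (Definition \ref{DEFPH}) there is a single component, and much more is true.

\begin{theorem}[Accessibility and exponential mixing]\label{THMPH}
For the typical \(C^k\) metric conformal to \(g\), if the geodesic flow \(\varphi^t\) is partially hyperbolic, then it is accessible and Bernoulli, and there are \(C,c>0\) such that
\[
\Big|\int F\circ\varphi^t\,G\,dm-\int F\,dm\int G\,dm\Big|\le Ce^{-c|t|}\|F\|_{\mathrm{Lip}}\|G\|_{\mathrm{Lip}}
\]
for all \(t\in\R\) and all Lipschitz functions \(F,G\).
\end{theorem}

\begin{corollary}[No hidden integrals]
For the typical \(C^k\) metric conformal to \(g\), every measurable first integral of the geodesic flow takes only countably many values on a full-measure subset of the chaotic set.
\end{corollary}
\begin{proof}
It is almost everywhere constant on each set in Theorem \ref{THMComponents}.
\end{proof}

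\begin{corollary}[Generic ergodicity]\label{CORGeneric}
For \(2\le r\le\infty\), weak mixing, and hence ergodicity, is residual among the \(C^r\) metrics on \(N\) with partially hyperbolic geodesic flow. The same holds within the conformal class of any smooth metric.
\end{corollary}
\begin{proof}
Identify all unit tangent bundles with the bundle \(M\) of tangent rays. Take \(F\) in a countable dense subset of \(C(M\times M)\) and \(i\in\N\). The metrics for which some time average of \(F\) under \(\varphi^t\times\varphi^t\) is within \(1/i\) of its mean in \(L^2(m\times m)\) form a \(C^2\)-open set, and the intersection of these sets is the set of weakly mixing metrics. By Theorem \ref{THMPH}, each of them contains arbitrarily \(C^k\)-small conformal perturbations of any smooth metric with partially hyperbolic flow. By openness these perturbations can be taken smooth, and \(k\) is arbitrary.
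\end{proof}

\begin{remark}
We do not prove that these properties hold on open sets. The metrics in the two theorems have any prescribed finite smoothness, and only Corollary \ref{CORGeneric} reaches \(C^\infty\). Theorem \ref{THMComponents} does not say that the chaotic set has positive measure, and it says nothing about orbits whose exponents all vanish.
\end{remark}

\subsection*{Earlier work}
Anosov geodesic flows mix exponentially \cite{Liverani}. Carneiro and Pujals found open sets of metrics whose flows are partially hyperbolic but not Anosov \cite{CarneiroPujals}. De Jesus, Pi\~neyr\'ua and Roma\~na obtained examples by conformal deformation \cite{dJPR1}, as well as an open set of transitive examples with conjugate points, for which they raise the question of ergodicity \cite[\S6]{dJPR2}. In all these open sets, ergodicity is generic and exponential mixing is dense by the results above.

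Among diffeomorphisms, stable accessibility is \(C^1\)-dense \cite{DW}. It is \(C^r\)-dense if the center is one-dimensional \cite{HHU}, and under pinching, bunching and coherence assumptions \cite{LeguilZhang}. Together with center bunching it gives the K-property \cite{BW}. As reported in \cite{RH}, Feng and Zhu have announced its \(C^r\)-density in general, and Burns, F.~and J.~Rodriguez Hertz, Ures and Wilkinson have announced that ergodicity is \(C^r\)-open and dense among stably accessible conservative diffeomorphisms for \(r>2\).

These results do not apply to geodesic flows, because a change of metric is never local in phase space. It affects every geodesic that crosses its support, and it affects a geodesic together with its time reversal. As in Rifford's closing argument \cite{Rifford}, we steer a geodesic by a conformal change at a place that the other relevant geodesics avoid. Random perturbations were used in partial hyperbolicity by Tsujii \cite{Tsujii} and by Leguil and Zhang \cite{LeguilZhang}, and independent bumps at many scales appear in \cite{GenericC1}. We also borrow the trace method from random matrix theory \cite{Wigner} and the moment method from the study of occupation densities \cite{GH}. Both theorems rest on Proposition \ref{PRPCancellation}, which says that averages along stable and unstable plaques are almost orthogonal at high frequencies.

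\section{Background}
Let \(\pi\colon M\to N\) be the unit tangent bundle of \(g\), let \(d=2n-1\) be its dimension, and let \(m_0\) be the Liouville measure of \(g\). After rescaling vectors, the geodesic flow of \(e^{2h}g\) is the flow on \(M\) generated by
\begin{equation}\label{eqField}
X_h=e^{-h}\big(X_0+(\nabla h)^\perp\big),
\end{equation}
where \((\nabla h)^\perp\) is the vertical lift at \(z\in M\) of the part of \(\nabla h\) normal to \(z\). It preserves a multiple \(m\) of \(e^{nh}m_0\), and \(\varphi^t(-z)=-\varphi^{-t}z\). Distances in \(N\) are measured with \(g\), and distances in \(M\) with an auxiliary smooth metric. Unless stated otherwise, densities, \(L^p\)-norms and \(\langle\cdot,\cdot\rangle\) refer to \(m_0\).

\begin{definition}[Partial hyperbolicity, accessibility]\label{DEFPH}
A flow is \emph{partially hyperbolic} if there are an invariant splitting \(TM=E^s\oplus E^c\oplus E^u\) into nontrivial continuous bundles and a \(t>0\) such that
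\[
\|D\varphi^tv^s\|<\min(1,\|D\varphi^tv^c\|)\le\max(1,\|D\varphi^tv^c\|)<\|D\varphi^tv^u\|
\]
for unit vectors \(v^s,v^c,v^u\) of these bundles at a common point. It is \emph{accessible} if any two points are joined by finitely many arcs in leaves of the foliations \(W^s,W^u\) tangent to \(E^s,E^u\).
\end{definition}

We use the following facts about a \(C^2\) diffeomorphism \(f\) that preserves a probability measure \(m\) with positive \(C^2\) density. Each statement about unstable manifolds has a stable counterpart.
\begin{enumerate}[label=(F\arabic*)]
\item\label{FAC} At almost every point with positive top exponent, the Oseledets space of that exponent is tangent to a \emph{fast unstable manifold}. The conditional measures of \(m\) on these manifolds are equivalent to their Riemannian volume \cite{Pesin,BarreiraPesin}.
\item\label{FPinsker} Every set in the Pinsker algebra agrees, up to a null set, with a union of Pesin unstable manifolds \cite[Theorem B]{LY}. These contain the fast and the strong unstable manifolds. The K-property means that the Pinsker algebra is trivial, and it implies mixing.
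\item\label{FPH} If \(f\) is partially hyperbolic, then \(E^u\) and the local leaves \(W^u_\delta(x)\) depend H\"older continuously on \(x\) and continuously on \(f\). The conditional measures of \(m\) on local leaves have densities whose ratio at two points is a positive H\"older function of the pair. The leafwise Jacobians of \(f^{-i}\), \(i\ge0\), have uniformly bounded distortion on local leaves. The constants are uniform for \(C^2\)-bounded families that are \(C^1\)-close to \(f\) \cite{BrinPesin,PesinLectures}.
\item\label{FBernoulli} If \(f\) mixes exponentially, then it is Bernoulli \cite{DKRH}.
\end{enumerate}
A flow is K or Bernoulli when one, and hence every, nontrivial time-\(t\) map is.

The letter \(\eps\) denotes a small power of \(1/2\). Let \(\Pi_\eps F(z)=\int k_\eps(z,z')F(z')\,dm_0(z')\) be a standard mollifier at scale \(\eps\) with \(k_\eps\ge0\) and \(\Pi_\eps1=1\). The kernel \(\psi_\eps\) of \(\Delta_\eps=\Pi_\eps-\Pi_{2\eps}\) is supported where \(d(z,z')\le2\eps\), and
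\begin{equation}\label{eqPsi}
|\psi_\eps|\le C\eps^{-d},\qquad \operatorname{Lip}\psi_\eps\le C\eps^{-d-1},\qquad\int\psi_\eps(z,z')\,dm_0(z')=0.
\end{equation}

\section{Perturbations}
\subsection*{The random metric}
For a unit-speed line \(l\) in \(\R^n\) with \(|l(0)|\le3\), the linear map
\[
\mathcal L_l\phi=\Big(\int\phi(l(s))\,ds,\ \int s\nabla^\perp\phi(l(s))\,ds,\ \int\nabla^\perp\phi(l(s))\,ds\Big)
\]
sends \(C_c^\infty(B(0,4))\) onto \(\R\times l^\perp\times l^\perp\), since the value and the normal gradient of \(\phi\) can be prescribed freely along \(l\) near \(l(0)\). By compactness there are \(\phi_1,\dots,\phi_D\in C_c^\infty(B(0,4))\) on whose span every \(\mathcal L_l\) is onto.

For \(j\ge j_0\), with \(j_0\) large, choose a maximal \(2^{-j}\)-separated set \(N_j\subset N\). Identify each \(T_qN\), \(q\in N_j\), isometrically with \(\R^n\), and put
\[
h_\omega=h_0+\sum_{j\ge j_0}2^{-j(k+1)}\sum_{q\in N_j}\sum_{i=1}^D\omega_{j,q,i}\,\phi_i\circ(2^j\exp_q^{-1}).
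\]
The \(\omega_{j,q,i}\) are independent, with a common smooth density supported in \([-1,1]\). The \(j\)th \emph{layer} of this sum has \(C^k\) norm \(O(2^{-j})\), so the law \(\Pp\) of \(h_\omega-h_0\) has compact support. It does not depend on \(h_0\), which we now fix.

Choose \(\tau\in(0,1)\) so that \(10\tau\) is less than the injectivity radius of every \(e^{2h_\omega}g\). Write \(\varphi^t=\varphi_\omega^t\) for the flow and \(f=f_\omega=\varphi^\tau_\omega\). Fix \(\Lambda>0\) with \(\operatorname{Lip}\varphi^t\le Ce^{\Lambda|t|}\). Constants \(C,c>0\) do not depend on the scales \(\eps,\rho,r,T\) used below. They do not depend on \(\omega\) either, except in statements that hold almost surely.

\begin{lemma}[Steering]\label{LEMSteering}
Let \(\rho=2^{-j}\) be small and \(q\in N_j\), and fix all coordinates except \(b=\omega_{j,q}\in[-1,1]^D\). Suppose that for \(b=0\) the point \(\pi\varphi^{t_0}z\) is within \(3\rho\) of \(q\) for some \(t_0\in[\tau/4,3\tau/4]\). Then the random point \(f_b(z)\) has a density with Lipschitz norm at most \(C\rho^{-A}\), where \(A=(k+2)(d+1)\).
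\end{lemma}
\begin{proof}
Apply \eqref{eqField} with the metric for \(b=0\) in place of \(g\), and let \(\gamma\) be the geodesic of \(z\). To first order, an additional conformal factor \(e^{2h}\) shifts \(f(z)\) along the flow by \(-\int h\circ\gamma\). It shifts \(f(z)\) normally by \((Y,Y')(\tau)\), where
\[
Y''+R(Y,\dot\gamma)\dot\gamma=(\nabla h)^\perp,\qquad Y(0)=Y'(0)=0.
\]
Take \(h=\phi\circ(\rho^{-1}\exp_q^{-1})\). Then \(\gamma\) meets the support only for \(|t-t_0|\le C\rho\). Afterwards \(Y\) is the Jacobi field whose value and derivative at \(t_0\), in a parallel frame, are
\[
\int(-s+O(s^3))(\nabla h)^\perp(\gamma(t_0+s))\,ds
\quad\text{and}\quad
\int(1+O(s^2))(\nabla h)^\perp(\gamma(t_0+s))\,ds.
\]
Magnified by \(1/\rho\), the curve \(\gamma\) is \(C^1\)-close to a line \(l\), and the metric is close to a constant multiple of the Euclidean one. Divide the shift along the flow and the first of these integrals by \(\rho\). The three quantities then form \(\mathcal L_l\phi+o(1)\) as \(\rho\to0\), uniformly, up to signs and factors bounded above and below.

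Hence the derivative of \(b\mapsto f_b(z)\) at \(0\) has a \(d\times d\) submatrix whose inverse has norm at most \(C\rho^{-k-2}\). The \(b\)-derivative of the vector field has \(C^1\) norm \(O(\rho^{k-1})\), so the second derivatives of \(b\mapsto f_b(z)\) are \(O(\rho^{2k-2})=o(\rho^{k+2})\). When the other \(D-d\) coordinates are fixed, this map is therefore an embedding of the \(d\)-cube whose inverse is \(C\rho^{-k-2}\)-Lipschitz, and the logarithm of its Jacobian has bounded derivative. Change variables and integrate over the other coordinates.
\end{proof}

\subsection*{Finding room for a bump}
For large \(T\) put \(\Oc(w)=\{\pm\varphi^tw:|t|\le T+\tau\}\). We say that \(y\) is \emph{\(r\)-recurrent in the past} if \(d(y,\pm\varphi^{-t}y)<r\) for some sign and some \(t\in[\tau,T+\tau]\). Recurrence \emph{in the future} is defined with \(\varphi^t\). Separation in phase space provides room in the base:

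\begin{lemma}[Crossings]\label{LEMCrossings}
Let \(\rho\) be small and \(r=\sqrt\rho\). The set of \(t\in[-\tau,\tau]\) for which \(\pi\varphi^ty\) is within \(10\rho\) of \(Z\) has measure at most \(CTr\) in each of these cases:
\begin{enumerate}
\item \(Z=\pi\varphi^{[-T,T]}w\) and \(d(y,\Oc(w))\ge r\),
\item \(Z=\pi\varphi^{[-T,-2\tau]}y\) and \(y\) is not \(r\)-recurrent in the past,
\item \(Z=\pi\varphi^{[2\tau,T]}y\) and \(y\) is not \(r\)-recurrent in the future.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut \(Z\) into \(O(T)\) arcs of length at most \(\tau\), and put \(w=y\) in the last two cases. Suppose that \(\pi\varphi^{t_1}y\) and \(\pi\varphi^{t_2}y\) are within \(10\rho\) of points \(\pi\varphi^{s_1}w\) and \(\pi\varphi^{s_2}w\) of one arc. A short geodesic is determined by its endpoints, so \(\varphi^{t_1}y\) is within \(C\rho/|t_1-t_2|\) of \(\pm\varphi^{s_1}w\). Thus \(y\) is within \(C\rho/|t_1-t_2|\) of \(\pm\varphi^{s_1\mp t_1}w\). The hypothesis gives \(|t_1-t_2|\le C\rho/r=Cr\).
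\end{proof}

\begin{lemma}[Contracted sets]\label{LEMContracted}
Let \(a>0\), and let \(P\subset M\) satisfy
\begin{equation}\label{eqContracted}
d(\varphi^{-t}y,\varphi^{-t}y')\le Ce^{-at}d(y,y')\qquad\text{for }y,y'\in P,\ 0\le t\le T.
\end{equation}
If \(T\) is large and \(r\) is small, then the points of \(P\) within \(r\) of an orbit segment of length \(\tau\) form a set of diameter at most \(Cr\). The points of \(P\) that are within \(r\) of a given \(\Oc(w)\), or are \(r\)-recurrent in the past, are covered by \(CT\) sets of diameter \(Cr\). The same holds with time reversed.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eqTransverse}
d(\varphi^ty,y')\ge c\,d(y,y')\qquad\text{for }y,y'\in P,\ |t|\le\tau.
\end{equation}
This is clear if \(|t|\) is at most a small multiple of \(d(y,y')\). Otherwise, for a large fixed \(s\),
\[
d(\varphi^{t-s}y,\varphi^{-s}y')\ge c|t|-Ce^{-as}d(y,y')\ge c'd(y,y'),
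\]
and \(\varphi^{-s}\) is Lipschitz. The first assertion follows from \eqref{eqTransverse}, and \(\Oc(w)\) consists of \(O(T)\) orbit segments of length \(\tau\).

For recurrence, fix a large \(s\) and first let \(\tau\le t\le s\). If \(d(y,-\varphi^{-t}y)<r\), then \(z=\varphi^{-t/2}y\) satisfies \(d(z,-z)\le Cr\), which is impossible. If \(d(y,\varphi^{-t}y)<r\), replace \(t\) by a multiple in \([s,2s]\) and \(r\) by \(Cr\). So we may assume \(t\ge s\). Suppose that \(y,y'\in P\) are recurrent with the same sign, at times that differ by at most \(\tau\). By \eqref{eqContracted} there is a \(|t'|\le\tau\) with \(d(\varphi^{t'}y,y')\le Cr+Ce^{-as}d(y,y')\). For large \(s\), \eqref{eqTransverse} now gives \(d(y,y')\le Cr\).
\end{proof}

\section{Cancellation}
The next definition isolates what we need from invariant manifolds.

\begin{definition}[Plaque system]\label{DEFPlaques}
An \emph{unstable plaque system} with parameters \((a,\eps,T,\Gamma)\) assigns to each \(\omega\) a set \(B_\omega\subset M\) and points \(p_\omega(x,\xi)\in M\), jointly measurably. Here \(x\in B_\omega\), and \(\xi\) ranges over a fixed probability space with measure \(d\xi\). We require:
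\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} For each \(x\in B_\omega\), the set formed by \(x\) and the points \(p_\omega(x,\xi)\) satisfies \eqref{eqContracted}. The point \(p_\omega(x,\xi)\) lies in a given set of diameter \(r\) with probability at most \(C\Gamma r\).
\item\label{P2} The pairs \((x,\xi)\) with \(p_\omega(x,\xi)\) in a given \(\eps\)-ball have \(m_0\otimes d\xi\)-measure at most \(C\Gamma\eps^d\).
\item\label{P3} If \(x\in B_\omega\) and the vector fields of \(\omega\) and \(\omega'\) agree near \(\varphi_\omega^{[-T,0]}x\), then \(x\in B_{\omega'}\). If they also agree near \(\varphi_\omega^{[-T,0]}p_\omega(x,\xi)\), then \(d(p_\omega(x,\xi),p_{\omega'}(x,\xi))\le Ce^{-aT}\).
\end{enumerate}
A \emph{stable} plaque system is defined by reversing time.
\end{definition}

\begin{remark}\label{REMTails}
In \ref{P3} the two orbit segments are close at all times. Both are \(\omega'\)-orbits, and both approach the orbit of \(x\). So their distance at time \(-t\in[-T,0]\) is at most \(C\min(e^{\Lambda t-aT},e^{-at})\le Ce^{-a_1T}\), where \(a_1=a^2/(a+\Lambda)\).
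\end{remark}

\begin{proposition}\label{PRPCancellation}
For each \(a>0\) there are \(\gamma,\sigma_0>0\) and \(T_0\ge(d+2)/a\) with the following property. Suppose that for every small \(\eps\) we have unstable and stable plaque systems with \(T=T_0\log(1/\eps)\) and \(\Gamma=\eps^{-\gamma}\), and with constants independent of \(\eps\). Then almost surely the bilinear forms
\[
\mathcal B_\eps(G,G')=\int_{B^u\times B^s}G(x)G'(x')\iint\psi_\eps\big(p^s(x',\xi'),fp^u(x,\xi)\big)\,d\xi\,d\xi'\,dm_0(x)\,dm_0(x')
\]
on \(L^2\times L^2\) satisfy \(\|\mathcal B_\eps\|\le C\eps^{\sigma_0}\).
\end{proposition}
\begin{proof}
Put \(\kappa=1/(2A+2n)\). Choose \(\rho=2^{-j}\) within a factor \(2\) of \(\eps^\kappa\), and let \(r=\sqrt\rho\). Fix an integer \(L\ge2(d+1)/\kappa\), put \(\gamma=1/(24L)\), and take \(T_0\ge(d+2)/a\) so large that \(e^{-a_1T}\le\eps^{2Ld+4}\). Viewing \(\mathcal B_\eps\) as an operator, we prove
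\begin{equation}\label{eqTrace}
\E\operatorname{tr}(\mathcal B_\eps^*\mathcal B_\eps)^L\le C\eps^{1/4}.
\end{equation}
The trace dominates \(\|\mathcal B_\eps\|^{2L}\), so the Borel--Cantelli lemma then gives the proposition with \(\sigma_0=1/(16L)\).

The trace is an integral over cycles of \(2L\) \emph{legs}, which are alternately unstable and stable. Leg \(i\) consists of a center \(x_i\), a left end \(p(x_i,\xi_i)\) and a right end \(p(x_i,\xi_i')\). The variables \(x_i,\xi_i,\xi'_i\) carry a product measure that does not depend on \(\omega\). \emph{Corner} \(i\) consists of the right end of leg \(i\) and the left end of leg \(i+1\), with indices modulo \(2L\). Call these points \(z_i^-\) and \(z_i^+\), where \(z_i^-\) is the one on the unstable leg. The integrand is
\[
\Psi=\prod_{i=1}^{2L}\Psi_i,\qquad\Psi_i=\psi_\eps(z_i^+,fz_i^-),
\]
with \(\Psi=0\) if some center is not in its set \(B^u\) or \(B^s\). By \ref{P2} and \eqref{eqPsi},
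\begin{equation}\label{eqOneLeg}
\text{the integral of }|\Psi_i|\text{ over either adjacent leg is at most }C\Gamma.
\end{equation}

\emph{Cycles without a clear corner.}
For \(i<2L\), say that corner \(i\) is \emph{blocked from the left} if the right end of leg \(i\) is within \(r\) of \(\Oc(w)\) for another point \(w\) of legs \(1,\dots,i\), or if it is \(r\)-recurrent in the direction of time in which its leg contracts. Define \emph{blocked from the right} in the same way, with the left end of leg \(i+1\) and legs \(i+1,\dots,2L\). A corner \(i<2L\) that is blocked from neither side is \emph{clear}.

If there is no clear corner, then at least \(L\) corners are blocked from the same side, say the left. Fix these corners, bound \(|\Psi_{2L}|\) by \(C\eps^{-d}\), and integrate over legs \(2L,2L-1,\dots,1\) in turn. On each leg integrate over \(\xi'_i\) first. By Lemma \ref{LEMContracted} and \ref{P1}, each blocked corner contributes a factor \(C\Gamma Tr\). Together with \eqref{eqOneLeg}, this bounds the integral of \(|\Psi|\) over cycles without a clear corner by
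\begin{equation}\label{eqBlocked}
C\eps^{-d}\Gamma^{2L}(\Gamma Tr)^L\le C\eps^{1/4},
\end{equation}
for every \(\omega\).

\emph{Choosing a bump.}
The \emph{tails} of a cycle are the curves \(\pi\varphi^{[-T,0]}w\) for the points \(w\) of unstable legs and \(\pi\varphi^{[0,T]}w\) for those of stable legs. Let \(\bar\varphi\) be the flow with all layers from the \(j\)th on deleted. The \emph{bridge} of corner \(i\) is \(\pi\bar\varphi^{[0,\tau]}z_i^-\). It is within \(o(\rho)\) of \(\pi\varphi^{[0,\tau]}z_i^-\).

For \(q\in N_j\), let \(\alpha\) be the distance from \(q\) to the middle half of bridge \(i\), and let \(\beta\) be its distance to the tails and the other bridges. Let \(c_{i,q}\in[0,1]\) be a \(C/\rho\)-Lipschitz function of \((\alpha,\beta)\) with
\[
c_{i,q}=1\ \text{ if }\alpha\le3\rho/2\text{ and }\beta\ge6\rho,\qquad
c_{i,q}=0\ \text{ if }\alpha\ge2\rho\text{ or }\beta\le5\rho.
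\]
Put \(c_{i,q}=0\) if some center is not in its set.

Suppose that \(\Psi\ne0\) and that corner \(i\) is clear. Then \(d(z_i^+,fz_i^-)\le2\eps=o(\rho)\). Apply Lemma \ref{LEMCrossings} to each of the two points of the corner and to the curves on its side. The parts of length \(2\tau\) at which the tails of \(z_i^\pm\) begin stay away from the middle half of the bridge, by the choice of \(\tau\). Since \(Tr\to0\), some point of that middle half is at distance at least \(9\rho\) from all tails and other bridges. Hence \(c_{i,q}=1\) for some \(q\).

Order the \(O(\rho^{-n})\) pairs \((i,q)\) and put
\[
\tilde c_{i,q}=c_{i,q}\prod_{(i',q')<(i,q)}(1-c_{i',q'}).
\]
Then \(1-\sum\tilde c_{i,q}=\prod(1-c_{i,q})\), so the integral of \((1-\sum\tilde c_{i,q})|\Psi|\) is bounded by \eqref{eqBlocked}.

\emph{Averaging over the bump.}
Fix \((i,q)\), the variables of the cycle, and all coordinates of \(\omega\) except \(b=\omega_{j,q}\). Suppose that \(c_{i,q}>0\) for some value of \(b\). For this value the tails, and the true geodesic segments at the other corners, avoid the support of the bump. By \ref{P3} and Remark \ref{REMTails}, as \(b\) varies the centers stay in their sets, and all ends, tails and bridges move by at most \(Ce^{-a_1T}\). So do the points \(fz^-_{i'}\) for \(i'\ne i\). Writing a superscript \(0\) for values at \(b=0\), we get from \eqref{eqPsi} and the choice of \(T_0\) that
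\[
\tilde c_{i,q}\Psi=\tilde c^{\,0}_{i,q}\Big(\prod_{i'\ne i}\Psi^0_{i'}\Big)\psi_\eps\big(z_i^{+,0},f_bz_i^{-,0}\big)+O(\eps^2).
\]
This also holds if \(c_{i,q}=0\) for all \(b\).

Only the last factor of the main term depends on \(b\). If \(\tilde c^{\,0}_{i,q}>0\), then Lemma \ref{LEMSteering} applies to \(z_i^{-,0}\). Since \(\psi_\eps(z,\cdot)\) has mean zero, bounded \(L^1\) norm and support of diameter \(O(\eps)\), the average of this factor over \(b\) is \(O(\eps\rho^{-A})\). The other factors form an open chain, so by \eqref{eqOneLeg} their absolute value has integral at most \(C\Gamma^{2L}\). Summing over \((i,q)\) gives at most
\[
C\rho^{-n}(\eps\rho^{-A}\Gamma^{2L}+\eps^2)\le C\eps^{1/4},
\]
which proves \eqref{eqTrace}.
\end{proof}

\section{Ergodic components}
Membership in a Pesin set depends on an infinite orbit, so it does not satisfy \ref{P3}. We therefore work with finite-time Pesin sets.

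\subsection*{Finite-time plaques}
Fix rational numbers \(a\in(0,1)\) and \(\lambda\ge2a\), integers \(K\ge1\) and \(1\le d_1<d\), and a coordinate patch in \(M\) with a constant splitting \(\hat E\oplus\hat F\), where \(\dim\hat E=d_1\). We use a finite atlas and rational splittings, so there are countably many choices. Let \(\gamma,T_0\) be given by Proposition \ref{PRPCancellation} for the rate \(a/2\), and put
\[
\eta=\min\big(a/10,\ \gamma\tau/(5dT_0)\big).
\]
Give \(\R^{d_1}\times\R^{d-d_1}\) the maximum of the two Euclidean norms. For \(J\in\N\cup\{\infty\}\), let \(B_J\) be the set of \(x\) in the patch for which there are linear isomorphisms \(A_i\colon\R^{d_1}\times\R^{d-d_1}\to T_{f^{-i}x}M\), \(0\le i\le J\), such that
\begin{itemize}
\item \(\|A_i\|\le1\) and \(\|A_i^{-1}\|\le Ke^{\eta i}\),
\item \(A_{i-1}^{-1}Df\,A_i\) is block diagonal, its first block has singular values in \([e^{\lambda-\eta},e^{\lambda+\eta}]\), and its second block has norm at most \(e^{\lambda-a}\),
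\item \(A_0^{-1}\hat E\) and \(A_0^{-1}\hat F\) have slope at most \(1/10\) over the first and second factor, respectively.
\end{itemize}
By the Oseledets--Pesin reduction \cite{BarreiraPesin}, the countably many sets \(B_\infty\) cover almost all of the chaotic set. For finite \(J\) the admissible \((A_i)\) form a compact set. We select them as a Borel function of the orbit segment and of the derivatives of \(f\) along it.

Use the charts \(\exp\circ A_i\) on the boxes of radius \(\delta e^{-ai}\). There the derivative of \(f\) is within \(CK\delta\) of its value at \(0\). Call a vector \emph{horizontal} if its slope is at most \(1\), and \emph{vertical} otherwise. For small \(\delta\) we then have:
\begin{itemize}
\item \(f\) preserves the class of horizontal chords and the class of chords of slope at most \(1/2\), and expands them by a factor in \([e^{\lambda-2\eta},e^{\lambda+2\eta}]\),
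\item a chord with vertical image is vertical, and is expanded by at most \(e^{\lambda-a+\eta}\).
\end{itemize}
Put \(R=e^{-(\lambda-2\eta)J}\). The second property has this consequence.
\begin{enumerate}[label=(\(*\))]
\item\label{Star} Suppose that two orbit segments stay in the boxes and start in the \(J\)th box within \(Ce^{\eta J}R\) of \(0\). If they end with a vertical chord, then this chord has length at most \(Ce^{-aJ/2}\).
\end{enumerate}
For \(|y|\le R\) and large \(J\), start with the flat graph at height \(y\) in the \(J\)th box and apply the graph transform \(J\) times. The graphs have slope at most \(1/2\), and the one in the \(i\)th box has height at most \(e^{(\lambda-a+\eta)(J-i)}R\le\delta e^{-ai}/2\) over the origin. So they cross the boxes. Call the last one \(W_y\).

Let \(\xi\) be uniformly distributed in a small ball about \(0\) in \(\hat E\). Define \(p_J(x,\xi)\) as the point of \(W_0\) that lies in \(\exp_x(\xi+\hat F)\). It is a bi-Lipschitz function of \(\xi\). We take the ball so small that these points have coordinates of norm at most \(\delta/(2K)\). For \(J=\infty\) the graph transforms converge to the local fast unstable manifold, and we define \(p_\infty\) in the same way. The backward orbit of \(p_\infty(x,\xi)\) stays in the boxes of the charts chosen for any finite \(J\), so \ref{Star} gives
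\begin{equation}\label{eqFiniteInfinite}
d(p_J(x,\xi),p_\infty(x,\xi))\le Ce^{-aJ/2}\qquad\text{for }x\in B_\infty.
\end{equation}

\begin{lemma}\label{LEMPesinPlaques}
With \(T=T_0\log(1/\eps)\) and \(J=\lfloor T/\tau\rfloor\), the pair \((B_J,p_J)\) is an unstable plaque system with parameters \((a/2,\eps,T,\eps^{-\gamma})\).
\end{lemma}
\begin{proof}
Property \ref{P1} holds by construction. In \ref{P3} the charts for \(\omega\) and \(\omega'\) coincide, and both plaque points have \(\omega'\)-orbits to which \ref{Star} applies.

For \ref{P2} fix a ball \(B(z,\eps)\), and let \(Z\) be the set of \(x\in B_J\) whose plaque meets it. We must bound \(\eps^{d_1}m(Z)\). Take a maximal \(10R\)-separated subset of \(f^{-J}Z\), with \(S\) points. Then \(m(Z)\le CSR^d\).

Let \(f^{-J}x\) be one of these points, and let \(w\in B(z,\eps)\) lie on the plaque of \(x\). For \(|y|\le R\), the graph \(W_y\) has a point \(w_y\) with the same first coordinate as \(w\). The chord from \(w\) to \(w_y\) stays vertical under backward iteration. So \(f^{-J}w_y\) has coordinates of norm at most \(3R\), and \ref{Star} gives \(d(w,w_y)\le\eps\). Therefore the flat disk of radius \(\eps e^{-(\lambda+2\eta)J}\) about \(f^{-J}w_y\) is mapped by \(f^J\) into \(B(z,C\eps)\). Integrating over \(y\), we find that the part of \(f^{-J}B(z,C\eps)\) within \(4R\) of \(f^{-J}x\) has measure at least
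\[
ce^{-d\eta J}R^{d-d_1}\big(\eps e^{-(\lambda+2\eta)J}\big)^{d_1}\ge ce^{-5d\eta J}R^d\eps^{d_1}.
\]
These \(S\) parts are disjoint, and \(f\) preserves \(m\). Hence \(\eps^{d_1}m(Z)\le Ce^{5d\eta J}\eps^d\le C\eps^{d-\gamma}\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMComponents}]
Take a set \(B^u_\infty\) as above, and a set \(B^s_\infty\) defined in the same way for \(f^{-1}\), with the same \(a\). Proposition \ref{PRPCancellation} holds almost surely for all these countably many pairs.

Define forms \(\mathcal A_\eps\) by the formula for \(\mathcal B_\eps\), with \(k_\eps\), \(B_\infty\), \(p_\infty\) in place of \(\psi_\eps\), \(B_J\), \(p_J\). They have bounded kernels, so they are compact. Since \(B_\infty\subset B_J\), Lemma \ref{LEMPesinPlaques} and \eqref{eqFiniteInfinite} give
\[
\|\mathcal A_\eps-\mathcal A_{2\eps}\|\le C\eps^{\sigma_0}+C\eps^{-d-1}e^{-aJ/2}\le C(\eps^{\sigma_0}+\eps).
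\]
Thus \(\mathcal A_\eps\) converges in norm to a compact form \(\mathcal A\).

By \ref{FAC}, the image of \(m_0|_{B^u_\infty}\otimes d\xi\) under \(p^u_\infty\) has a density \(\varrho^u\). This density is positive almost everywhere on \(B_\infty^u\), because almost every point of a subset of \(B_\infty^u\) is a leafwise density point of that subset. Define \(\varrho^s\) likewise. If \(P\) belongs to the Pinsker algebra of \(f\), then \ref{FPinsker} and Fatou's lemma give
\[
\mathcal A(1_{f^{-1}P},1_P)=\lim_{\eps\to0}\langle\Pi_\eps(1_P\,f_*\varrho^u),1_P\,\varrho^s\rangle\ge\int_P(f_*\varrho^u)\,\varrho^s\,dm_0,
\]
where \(f_*\) is the push-forward of densities. As \(m(P)\to0\), the \(L^2\)-normalized indicator of \(P\) tends weakly to \(0\). By compactness the left side is therefore \(o(m(P))\), uniformly in \(P\).

Cut the nonatomic part of the Pinsker algebra into sets of small measure and add up these inequalities. In the limit, \((f_*\varrho^u)\varrho^s\) vanishes almost everywhere on the nonatomic part. So \(f(B^u_\infty)\cap B^s_\infty\) is covered by atoms, up to a null set. A point with a positive exponent also has a negative one, so these intersections cover almost all of the chaotic set. That set is invariant and hence belongs to the Pinsker algebra. It is therefore a countable union of atoms.

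The flow commutes with \(f\), so it permutes the atoms, and by continuity it fixes each of them. The restriction of \(f\) to an atom has trivial Pinsker algebra.
\end{proof}

\section{Accessibility}
We turn to Theorem \ref{THMPH}. The parameters \(\omega\) with partially hyperbolic flow form an open set. Near such a parameter, freeze finitely many layers and absorb them into \(h_0\). By Fubini's theorem and a countable covering, we may assume that all the \(f_\omega\) are \(C^1\)-close to one partially hyperbolic map. We choose the metric on \(M\) adapted to that map \cite{Gourmelon}, and fix a small \(\delta>0\). The constants in \ref{FPH} are then uniform.

\subsection*{Random paths}
Choose a smooth splitting \(\hat E\oplus\hat F\) close to \(E^u\oplus(E^c\oplus E^s)\), and a smooth surjective bundle map \(V\colon M\times\R^{D'}\to\hat E\) of norm much less than \(\delta\). Let \(\xi\) have a smooth density supported in the unit ball of \(\R^{D'}\). Let \(p^u(x,\xi)\) be the point of \(W^u_\delta(x)\) that lies in \(\exp_x(V_x\xi+\hat F_x)\). For \(0<\ell\le1\) put
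\[
Q^u_\ell F(x)=\int F(p^u(x,\ell\xi))\,d\xi.
\]
Let \(R^u_\ell\) be the dual operator on measures and densities, and omit \(\ell\) when it is \(1\). Fix a small \(\theta>0\), such that in particular \(p^u\) is \(\theta\)-H\"older in \(x\). Let \(H_u\) be the space with norm
\[
\|v\|_u=\|v\|_2+\sup_{0<\ell\le1}\ell^{-\theta}\Big(\ell^{-\dim E^u}\int_M\int_{W^u_\ell(x)}|v(y)-v(x)|^2\,dy\,dm_0(x)\Big)^{1/2}.
\]
The operators \(f_*^{\pm1}\) and multiplication by a Lipschitz function are bounded on \(H_u\). Define \(p^s\), \(Q^s_\ell\), \(R^s_\ell\) and \(H_s\) in the same way.

A \emph{random path} from \(z_0=x\) has vertices
\[
z_i=p^u(z_{i-1},\xi_i)\ \text{ for odd }i,\qquad z_i=f^{-1}p^s(fz_{i-1},\xi_i)\ \text{ for even }i,
\]
with independent \(\xi_i\). Given the earlier vertices, \(z_i\) has bounded density on \(W^u_\delta(z_{i-1})\) or \(W^s_\delta(z_{i-1})\). The law of \(z_{2L}\) is \(\Kc^L\delta_x\), where
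\[
\Kc=f_*^{-1}R^sf_*R^u.
\]
Two measures are \emph{\(\eps\)-close} if they have a coupling supported on pairs at distance at most \(\eps\). We write \(H^\sigma\) for the usual Sobolev space of \(M\).

\begin{proposition}[Smoothing]\label{PRPSmoothing}
There is a \(\sigma\in(0,1)\) such that almost surely \(R^s\colon H_u\to H^\sigma\) and \(\Kc\colon L^2\to H^\sigma\) are bounded.
\end{proposition}

\begin{proposition}[Spreading]\label{PRPSpreading}
For each \(\eta\in(0,1)\) there are \(L\in\N\) and \(c>0\) such that almost surely the following holds for all small \(\eps\) and \emph{all} \(x\in M\). The measure \(\Kc^L\delta_x\) is \(2\eps\)-close to a sum \(Gm_0+\mu\) of positive measures with \(\|G\|_\infty\le C\eps^{-\eta}\) and \(\mu(M)\le\eps^c\).
\end{proposition}

These two results combine as follows.

\begin{proposition}\label{PRPAccessible}
Almost surely the flow is accessible and has the K-property.
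\end{proposition}
\begin{proof}
Take \(L\) for \(\eta=\sigma\theta^2/4\), and let \(\nu_x=\Kc^{L+1}\delta_x\). Given a small dyadic \(\eps_1\), choose \(\eps\) with \(\eps^{\theta^2}\) comparable to \(\eps_1^2\). Then \(\nu_x\) is \(C\eps_1^2\)-close to \(\Kc(Gm_0)+\Kc\mu\). Since \(\|\Delta_{\eps_1}F\|_2\le C\eps_1^\sigma\|F\|_{H^\sigma}\), we get
\[
\|\Delta_{\eps_1}\nu_x\|_1\le C(\eps_1+\eps_1^\sigma\eps^{-\eta}+\eps^c)\le C\eps_1^{c'},
\]
uniformly in \(x\). Each map \(x\mapsto\Pi_{\eps_1}\nu_x\in L^1\) is continuous, and these maps converge uniformly. So \(\nu_x\) has a density, which depends continuously on \(x\) in \(L^1\).

The measure \(\nu_x\) is carried by the accessibility class of \(x\). For nearby \(x\) and \(y\), the measures \(\nu_x\) and \(\nu_y\) are not mutually singular, so the two classes coincide. Since \(M\) is connected, there is only one class.

If \(P\) is in the Pinsker algebra, then \ref{FPinsker} and \ref{FPH} give \(1_P(x)=\nu_x(P)\) for almost every \(x\). The right side is continuous in \(x\), so \(P\) is trivial.
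\end{proof}

\subsection*{Smoothing}
\begin{lemma}\label{LEMAverages}
If \(\theta\) is small enough, then the following hold, as do their stable counterparts.
\begin{enumerate}
\item \(R^u_\ell1\le C\) and \(\|R_\ell^uv-v\|_2\le C\ell^\theta\|v\|_u\).
\item \(Q^u,R^u\colon L^2\to H_u\) and \(R^u\colon\mathrm{Lip}\to C^\theta\) are bounded.
\item There is an \(a>0\) such that \(B_\omega=M\) and \(p^u(x,\ell\xi)\) form a plaque system with \(\Gamma=1/\ell\), uniformly in \(\eps\), \(T\) and \(\ell\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(\chi_x\) be the density of \(V_x\xi\) on \(\hat E_x\), and let \(\zeta(x,y)\) be the \(\hat E_x\)-component of \(\exp_x^{-1}y\). Both are smooth in all variables. With respect to leaf volume, \(Q^u_\ell\) has the kernel
\[
\ell^{-\dim E^u}\chi_x(\zeta(x,y)/\ell)\,\big|\det D_y\zeta|_{E^u(y)}\big|.
\]
The kernel of \(R^u_\ell\) is the transpose of this one times the ratio of the conditional densities of \(m_0\). By \ref{FPH}, both kernels are H\"older for \(\ell=1\), which gives (2).

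In coordinates near \(y\) we have \(\zeta(x,y)=\mathrm{pr}(y-x)+O(\ell^2)\) on the support of the kernel, where \(\mathrm{pr}\) projects to \(\hat E_y\) along \(\hat F_y\). Taking \(\mathrm{pr}(y-x)\) as the variable of integration gives \(R^u_\ell1=1+O(\ell^\theta)\). Now (1) follows from the Cauchy--Schwarz inequality.

In (3), \ref{P1} is clear and \ref{P2} follows from (1). For \ref{P3} we use domination. There are a continuous function \(\nu\colon M\to(0,1)\) and a \(\kappa_0<1\), both independent of \(\omega\), with two properties. First, \(f^{-1}\) contracts \(W^u_\delta(x)\) by a factor of at most \(\kappa_0\nu(x)\). Second, in the exponential charts of radius \(\delta\) at \(x\) and \(f^{-1}x\), it maps chords in a center-stable cone containing \(\hat F\) to chords in that cone, and multiplies their length by at least \(\nu(x)\).

The two points \(y,y'\) compared in \ref{P3} differ by such a chord. For \(J=\lfloor T/\tau\rfloor\) steps both follow \(f_{\omega'}^{-1}\), and both approach the orbit of \(x\) at the first rate. Hence
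\[
d(y,y')\prod_{i<J}\nu(f^{-i}x)\le C\kappa_0^J\prod_{i<J}\nu(f^{-i}x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{PRPSmoothing}]
Apply Proposition \ref{PRPCancellation} to the systems of Lemma \ref{LEMAverages}(3) with \(\ell=\eps^\gamma\). Here \(\mathcal B_\eps(v,w)=\langle\Delta_\eps f_*R^u_\ell v,R^s_\ell w\rangle\). With \(\sigma_1=\min(\sigma_0,\gamma\theta)\), Lemma \ref{LEMAverages}(1) gives
\[
|\langle\Delta_\eps f_*v,w\rangle|\le C\eps^{\sigma_1}\|v\|_u\|w\|_s.
\]
Replace \(v\) by \(f_*^{-1}v\), take \(w=Q^sF\) with \(F\in L^2\), and sum over all scales below \(\eps\). This yields the first of the estimates
\[
\|R^s(v-\Pi_\eps v)\|_2\le C\eps^{\sigma_1}\|v\|_u,\qquad\|R^s\Pi_\eps v\|_{C^\theta}\le C\eps^{-d-1}\|v\|_2,
\]
and the second follows from Lemma \ref{LEMAverages}(2). Since \(C^\theta\subset H^{\theta/2}\), the part of \(R^sv\) with frequency above \(\lambda\) has \(L^2\) norm at most \(C(\eps^{\sigma_1}+\lambda^{-\theta/2}\eps^{-d-1})\|v\|_u\). Taking for \(\eps\) a small power of \(1/\lambda\) proves the claim for \(R^s\). The claim for \(\Kc\) follows because \(f_*R^u\) maps \(L^2\) to \(H_u\).
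\end{proof}

\subsection*{Spreading}
Call a path \(z_0,\dots,z_{2L}\) \emph{good} if no \(z_i\) with \(i\ge1\) is \(r\)-recurrent in the past or future, or is within \(r\) of \(\Oc(z_{i'})\) for some \(i'\ne i\).

\begin{lemma}\label{LEMGood}
There is a \(c>0\) such that, for each \(L\), small \(r\) and large \(T\), a random path from any point is good with probability at least \(1-CTr^c\).
\end{lemma}
\begin{proof}
We use the following estimate and its time reversal. Let \(W\) be an unstable ball of radius \(r_1\le\delta\), let \(t\ge0\), and let \(Z\) be the \(r\)-neighborhood of an orbit segment of length \(\tau\). Then
\begin{equation}\label{eqExpanding}
\operatorname{vol}(W\cap\varphi^{-t}Z)\le C\,\frac r{r_2}\operatorname{vol}W,\qquad\text{where }r_2=\min(\delta,r_1e^{at}).
\end{equation}
To see this, take a maximal set in \(\varphi^tW\cap Z\) that is \(r_2\)-separated in the leaf metric. The leaf balls of radius \(r_2\) about its points cover \(\varphi^tW\cap Z\). By Lemma \ref{LEMContracted}, each meets \(Z\) in a proportion at most \(Cr/r_2\). The balls of half that radius are disjoint, and their preimages lie in the ball concentric with \(W\) of radius \(Cr_1\). Bounded distortion gives \eqref{eqExpanding}.

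Define \(t_1\) by \(e^{\Lambda t_1}=r^{-1/2}\). We bound the probability of each way of failing to be good. By symmetry, assume that the later vertex involved is chosen on an unstable leaf.

\emph{Recurrence.} Lemma \ref{LEMContracted} handles the past. A return of \(y\) at a time \(t\in[\tau,t_1]\) with sign \(+\) makes \(y\) \(Cr^{1/2}\)-recurrent in the past. One with sign \(-\) is impossible, since \(\varphi^{t/2}y\) would be close to its negative. For \(t\ge t_1\), cover the local leaf by balls of radius \(r\) with bounded overlap. If a point of one such ball returns during \([t,t+\tau]\), then its image under \(\varphi^t\) is within \(Cr\) of one of two orbit segments determined by that ball. By \eqref{eqExpanding} this affects a proportion at most \(C(r+e^{-at_1})\) of the ball.

\emph{\(z_i\) near \(\Oc(z_{i'})\) with \(i'<i\).} This is covered by Lemma \ref{LEMContracted}.

\emph{\(z_i\) near \(\pm\varphi^tz_{i'}\) with \(i'>i\).} For \(t\ge0\) use \eqref{eqExpanding} with \(r_1=\delta\). For \(-t_1\le t\le0\), the point \(z_{i'}\) is within \(Cr^{1/2}\) of \(\Oc(z_i)\), which is the previous case. For \(t\le-t_1\), the point \(z_i\) is within \(r+Ce^{-at_1}\le Cr^c\) of \(\pm\varphi^tz_{i'-1}\). If \(i'-1=i\), this is recurrence at the scale \(Cr^c\). Otherwise \(z_{i'-1}\) is chosen on a stable leaf after \(z_i\), and the time reversal of \eqref{eqExpanding} applies.
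\end{proof}

\begin{proof}[Proof of Proposition \ref{PRPSpreading}]
Put \(\kappa=\eta/(3A+3n)\). Choose \(\rho=2^{-j}\) within a factor \(2\) of \(\eps^\kappa\), and let \(r=\sqrt\rho\). Fix \(L\ge2(d+1)/\kappa\), and let \(T=T_1\log(1/\eps)\), with \(T_1\) large in terms of \(L\).

For \(x,z\in M\), let \(\mathcal G\) be the set of good paths from \(x\) with \(z_{2L}\in B(z,2\eps)\). Let \(|\mathcal G|\) be its probability with respect to the \(\xi_i\). We claim that for every \(I\in\N\),
\begin{equation}\label{eqTail}
\Pp\big(|\mathcal G|\ge\eps^{d-\eta}\big)\le C_I\eps^{\eta I/2}.
\end{equation}
This suffices. Indeed, let \(z\) range over an \(\eps\)-net. Let \(x\) range over a net of polynomial size in \(1/\eps\), so fine that by H\"older continuity every \(\Kc^L\delta_{x'}\) is \(\eps\)-close to some \(\Kc^L\delta_x\). For large \(I\), the Borel--Cantelli lemma gives \(|\mathcal G|<\eps^{d-\eta}\) for all these pairs and all small \(\eps\). Spreading the endpoint of each good path uniformly over its \(\eps\)-ball produces \(G\). The other paths produce \(\mu\), which is small by Lemma \ref{LEMGood}.

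To prove \eqref{eqTail}, call an \(I\)-tuple of paths \emph{clear} if each path has a vertex of odd index at distance at least \(r\) from \(\Oc(w)\) for every vertex \(w\) of the other paths. Fix all paths but one. By Lemma \ref{LEMContracted} and successive conditioning, the remaining path has no such vertex with probability at most \((CTr)^L\le\eps^d\). So the tuples in \(\mathcal G^I\) that are not clear have measure at most \(I\eps^d|\mathcal G|^{I-1}\). Let \(Z\) be the measure of the clear tuples in \(\mathcal G^I\). For small \(\eps\) we conclude that
\begin{equation}\label{eqLower}
|\mathcal G|\ge\eps^{d-\eta}\quad\text{implies}\quad Z\ge\eps^{(d-\eta)I}/2.
\end{equation}

Consider a clear tuple of good paths. By Lemma \ref{LEMCrossings}, path \(l\) has a vertex \(y_l\), of odd index \(i_l\), and a point \(q_l\in N_j\) with these properties:
\begin{itemize}
\item \(q_l\) is within \(\rho\) of \(\pi\varphi^{[\tau/4,3\tau/4]}y_l\),
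\item \(q_l\) is at distance at least \(9\rho\) from \(\pi\varphi^{[-T,0]\cup[\tau,T]}y_l\), and from \(\pi\varphi^{[-T,T]}w\) for every other vertex \(w\) of the tuple.
\end{itemize}
There are at most \((C\rho^{-n})^I\) choices of the \((i_l,q_l)\), and the \(q_l\) are distinct. Fix one choice, and fix all coordinates of \(\omega\) except the \(b_l=\omega_{j,q_l}\). Let \(\omega^0\) be the parameter in which all \(b_l\) are \(0\).

Let \(y_l^0\) be the vertex of index \(i_l\) computed with \(\omega^0\). Let \(\Theta_l(y)\) be the endpoint of the rest of path \(l\), computed with \(\omega^0\) and with \(y\) in place of \(fy_l\). Apart from the passage from \(y_l\) to \(fy_l\), each step of the \(\omega\)-path involves only orbit segments that avoid all \(I\) bumps. By \ref{P3}, computing such a step with \(\omega^0\) instead changes its result by at most \(Ce^{-aT}\). The steps are \(\theta\)-H\"older, so for large \(T_1\) we get
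\[
d(y_l,y_l^0)\le\eps\qquad\text{and}\qquad\Theta_l(f_\omega y_l^0)\in B(z,3\eps).
\]
In particular, the \(\omega^0\)-geodesic segment of length \(\tau\) from \(y_l^0\) passes within \(2\rho\) of \(q_l\) in its middle half, and stays at distance at least \(8\rho\) from the other \(q_{l'}\).

Now fix the \(\xi_i\) with \(i\le i_l\) in each path \(l\). They determine the \(y_l^0\), and we may assume that the last sentence holds. Then \(f_\omega y_l^0\) depends only on \(b_l\). These \(I\) points are thus independent, and by Lemma \ref{LEMSteering} their densities are at most \(C\rho^{-A}\). By Lemma \ref{LEMAverages}(1), the average of \((\Theta_l)_*m_0\) over the remaining \(\xi_i\) is at most \(Cm_0\). So \(\Theta_l(f_\omega y_l^0)\in B(z,3\eps)\) holds for all \(l\) with probability at most \((C\rho^{-A}\eps^d)^I\). Summing over the choices gives
\[
\E Z\le(C\rho^{-A-n}\eps^d)^I\le C_I\eps^{(d-\eta/3)I}.
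\]
With \eqref{eqLower} and Markov's inequality, this proves \eqref{eqTail}.
\end{proof}

\section{Mixing}
It remains to turn smoothing into a rate of mixing. This step is deterministic. It uses an anisotropic norm, in the spirit of \cite{Liverani}.

\begin{proof}[Proof of Theorem \ref{THMPH}]
Fix an \(\omega\) for which Propositions \ref{PRPSmoothing} and \ref{PRPAccessible} hold. For a Lipschitz function \(F\), let \(|F|_s\) be its Lipschitz constant along stable leaves, and put
\[
[F]=\sup\Big\{\Big|\int Fv\,dm\Big|:\|v\|_u\le1\Big\}\le C\|F\|_2.
\]
Let \(\|v\|_u\le1\). We have \(|F-Q^sF|\le C|F|_s\). By Proposition \ref{PRPSmoothing} and the smoothness of \(dm/dm_0\), we can write \(\int(Q^sF)v\,dm=\int Fv'\,dm\) with \(\|v'\|_{H^\sigma}\le C\). Expand \(v'=\sum_{i\ge0}v_i\) in dyadic spectral pieces of the Laplacian on \(M\), so that
\[
\|v_i\|_2\le C2^{-\sigma i},\qquad\|\nabla v_i\|_2\le C2^{(1-\sigma)i}.
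\]
The map \(f^{-1}\) preserves \(m\) and contracts unstable leaves. So for a large fixed integer \(S\), both \(v_i\circ f^{-Si}\) and its gradient along unstable leaves have \(L^2\) norm at most \(C2^{-\sigma i}\). By \ref{FPH} and the Poincar\'e inequality on leaves, \(\|v_i\circ f^{-Si}\|_u\le C2^{-\sigma i}\). For every \(K\) we obtain
\begin{equation}\label{eqRenewal}
[F]\le C|F|_s+P_K(F)+C\sum_{i>K}2^{-\sigma i}[F\circ f^{-Si}].
\end{equation}
Here \(P_K(F)\) is a constant times the norm of the functional \(w\mapsto\int Fw\,dm\) on the finite-dimensional space that contains the pieces with \(i\le K\).

Choose \(\beta>0\) with \(e^{\beta S}\le2^{\sigma/2}\) and \(|F\circ f^j|_s\le Ce^{-\beta j}|F|_s\) for \(j\ge0\). Then fix \(K\) so that \(C\sum_{i>K}2^{-\sigma i/2}\le1/2\) for the constant in \eqref{eqRenewal}. Let \(\mathcal X\) be the completion of the Lipschitz functions with \(m\)-mean zero in the norm
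\[
\|F\|_{\mathcal X}=|F|_s+\sup_{j\ge0}e^{-\beta j}[F\circ f^{-j}].
\]
The numbers \(x_j=e^{\beta j}[F\circ f^j]\) are at most \(\|F\|_{\mathcal X}\) for \(j\le0\). For \(j>0\), \eqref{eqRenewal} gives
\[
x_j\le C\|F\|_{\mathcal X}+e^{\beta j}P_K(F\circ f^j)+\tfrac12\sup_{i<j}x_i.
\]
It follows that
\[
\|F\circ f^j\|_{\mathcal X}\le Ce^{-\beta j}\|F\|_{\mathcal X}+2\max_{1\le i\le j}P_K(F\circ f^i).
\]
The last term is a continuous seminorm of finite rank on \(\mathcal X\). Hence \(U\colon F\mapsto F\circ f\) is bounded on \(\mathcal X\), and its essential spectral radius is less than \(1\) \cite{Hennion}.

Let \(F\) be Lipschitz with mean zero. Then \([F\circ f^j]\) is bounded for \(j\in\mathbb Z\), and \(P_K(F\circ f^j)\to0\) because \(f\) is mixing. By \eqref{eqRenewal}, \(\limsup_{j\to\infty}[F\circ f^j]\) is at most half of itself, so it is zero. Thus \(U^jF\to0\) for a dense set of \(F\in\mathcal X\). The spectral projections of the finitely many eigenvalues of modulus at least \(1\) must then vanish, so \(U\) has spectral radius less than \(1\).

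Since \(\|F\|_{\mathcal X}\le C\|F\|_{\mathrm{Lip}}\) and \(\|G\|_u\le C\|G\|_{\mathrm{Lip}}\), this is exponential mixing for \(f\). For the flow, write \(|t|=j\tau+s\) with \(0\le s<\tau\), and exchange \(F\) and \(G\) if \(t<0\). The Bernoulli property follows from \ref{FBernoulli}, and accessibility is Proposition \ref{PRPAccessible}.
\end{proof}

\end{document}
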